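\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{CorThm}[Thm]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{ThmCor}[Lem]{Theorem}
\newtheorem{Conj}[Lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\sdim}{\operatorname{sdim}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\alg}{\operatorname{alg}}
\newcommand{\trans}{\operatorname{trans}}

\begin{document}

\title[Counting algebraic relations for power functions]
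{Counting algebraic relations on sets defined by power functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Binyamini, Hirata-Kohno, Kawashima and Salant conjectured that a set definable
in a sharply o-minimal structure has, outside an algebraic part, only
$\poly(T)$ points lying on $k$-dimensional varieties over $\Q$ of degree and
logarithmic height at most $T$. From the zero estimates of Binyamini and Salant
they deduced a weak form of this for trajectories of polynomial vector fields
in dimension $n$, when $k<\sqrt n-1$.

We prove the strong form, for all $k$ and in all dimensions, for every set
definable in the real field with power functions. For arbitrary exponents we
use Schanuel's conjecture, a proof of which was announced in December 2026; for
almost all exponents we do not need it. The main new ingredient is a
Mordell--Lang theorem that counts points on all varieties of bounded degree and
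height at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subseteq\R^n$ be definable in an o-minimal structure and let
$0\le k<n$. For a pure-dimensional variety $V\subseteq\CC^n$ defined over $\Q$,
write $\operatorname t(V):=\deg V+\operatorname h(V)$, where
$\operatorname h(V)$ is the logarithmic height of the Chow form.

\begin{Def}[cf.\ {\cite[\S1.2]{BHKS}}]
Let $X(k,T)$ be the set of points of $X$ that lie on some $k$-dimensional
variety $V$ over $\Q$ with $\operatorname t(V)\le T$. Let $X^{\alg(k)}$ be the
set of $x\in X$ such that $\dim_x(X\cap W)\ge1$ for some complex variety $W$ of
dimension $k+1$, and put $X^{\trans(k)}:=X-X^{\alg(k)}$.
\end{Def}

Binyamini, Hirata-Kohno, Kawashima and Salant proposed the following extension
of Wilkie's conjecture from transcendence to algebraic independence.

\begin{Conj}[{\cite[Conjecture 1]{BHKS}}]\label{conj}
If $X$ is definable in a sharply o-minimal structure with sharp derivatives and
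$k<n-\dim X$, then $\#X^{\trans(k)}(k,T)\le\poly_X(T)$.
\end{Conj}

The case $k=0$ is the theorem of Binyamini, Novikov and Zak \cite{BNZ}. For
varieties of fixed degree the count is polynomial in the height
\cite[Theorem 2]{BHKS}. For varieties of growing degree, the zero estimates of
Binyamini and Salant \cite{BS} lead to the following result, which counts small
balls in place of points.

\begin{ThmCor}[{\cite[Theorem 4]{BHKS}}]\label{thm:bhks}
Let $X\subseteq\CC^n$ be a compact piece of a trajectory of a polynomial vector
field over a number field, satisfying the arithmetic D-property. If
$k<\sqrt n-1$, then $X(k,T)$ is covered by $\poly_X(T)$ balls of radius
$e^{-T}$.
\end{ThmCor}

For $\lambda\in\R^s$, let $\R^\lambda$ be the expansion of the real field by
the functions $x^{\lambda_1},\dots,x^{\lambda_s}$ on $(0,\infty)$. Its
definable sets are definable in $\R_{\exp}$, which is sharply o-minimal
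\cite{BCN} and is the model case for Conjecture~\ref{conj}. We prove the
conjecture for all of them.

\begin{Thm}[see \S\ref{sec:cor}]\label{thm:intro}
Let $X\subseteq\R^n$ be definable, with parameters, in $\R^\lambda$. Then there
is a constant $C$ depending only on $X$ such that for all $0\le k<n$ and
$T\ge2$,
\[
  \#X^{\trans(k)}(k,T)\le T^C .
\]
This holds for Lebesgue-almost every $\lambda\in\R^s$ independently of
Schanuel's conjecture, and for every $\lambda\in\R^s$ by Schanuel's conjecture.
\end{Thm}

A proof of Schanuel's conjecture, with a formalization in Lean, was announced
by OpenAI in December 2026 \cite{OAI}. We have not checked that proof. We use
only its statement, and only in Proposition~\ref{prop:S}(1).

To our knowledge, Conjecture~\ref{conj} was not previously known in any
structure other than the semialgebraic one. Theorem~\ref{thm:intro} covers the
one-parameter subgroups of real tori, which are used in \cite[\S2.3]{BHKS} to
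illustrate the difficulty of the conjecture. More generally, it covers the
trajectories of Darboux integrable vector fields. For these it counts points
rather than balls, in the whole range $k\le n-2$, with no compactness
assumption and no D-property.

\begin{CorThm}[see \S\ref{sec:cor}]\label{cor:intro}
Let $\xi$ be a polynomial vector field on $\R^n$ with $n-1$ first integrals
$f_i=\prod_j|P_j|^{\lambda_{ij}}$, where $P_j\in\R[x_1,\dots,x_n]$. Let $\gamma$
be a Zariski dense trajectory of $\xi$ along which the $P_j$ do not vanish and
the $df_i$ are independent. Then $\#\gamma(k,T)\le\poly_\gamma(T)$ for every
$k\le n-2$. The role of Schanuel's conjecture is as in
Theorem~\ref{thm:intro}.
\end{CorThm}

Schanuel's conjecture is qualitative. It places the points to be counted in
translates of algebraic subgroups, but it bounds neither the subgroups nor the
translations, and there are exponentially many varieties $V$ to consider. To
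control the translations we prove the following unconditional theorem. For
$U\subseteq\Gm^l$, let $U^\circ$ be the complement in $U$ of all
positive-dimensional translates of subtori contained in $U$. The \emph{size} of
a variety bounds the degrees and logarithmic heights of its equations; see
\S\ref{sec:elim}.

\begin{Thm}[see \S\ref{sec:MLproof}]\label{thm:ML}
Let $K\subseteq\R$ be a finitely generated field, let $\Gamma\subseteq\R_{>0}$
be a subgroup of finite rank, and let $l\ge1$. Then
\[
  \#\bigcup_U\big(U^\circ\cap\Gamma^l\big)\le\poly(T),
\]
where $U$ runs over all subvarieties of $\Gm^l$ of size at most $T$ over $K$.
\end{Thm}

For a single $U$, finiteness is due to Laurent \cite{Laurent}, and a bound
polynomial in the degree is due to R\'emond \cite{Remond}. We use R\'emond's
Vojta inequality; a version of it for several varieties appears in \cite{Dill}.
The accompanying gap principle of Mumford compares points of one variety, and
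we replace it by a descent that allows a different variety at each point.

The overall plan is modeled on Zilber's work on raising to powers
\cite{Zilber1,Zilber2}, which combines a predimension, the weak conjecture on
intersections with tori, and Mordell--Lang to obtain finiteness for a fixed
variety. Lemma~\ref{lem:CIT} below is a polynomial form of that weak
conjecture, close to results of Bombieri, Masser and Zannier \cite{BMZ}.

We do not reach Conjecture~\ref{conj} for $\R_{\exp}$ or for general
trajectories. The obstacle in $\R_{\exp}$ is that exponents may vary. For
example, the curve $(t,(1+1/t)^t,\dots,(1+j/t)^t)$ has a rational point for
each integer $t>0$, and these points lie in no group of finite rank. Our
argument also gives no explicit value for $C$.

\section{Preliminaries}

\subsection{Tori and power functions}

Varieties are closed and possibly reducible, and are identified with their
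complex points. For $u\in\Gm^l$ and an integer matrix $M$ with rows $m_i$ we
write $u^M:=(u^{m_i})_i$. Rational exponents are allowed when
$u\in\R_{>0}^l$. For $\mu\in\CC^l$ put
\[
  \omega_\mu:=\sum_i\mu_i\,\frac{du_i}{u_i}.
\]
For a subspace $A\subseteq\Q^l$, let $A_\R,A_\CC$ be its real and complex spans,
and let $H_A$ be the subtorus with Lie algebra $A^\perp$. A \emph{coset} is a
translate of a subtorus. We say that $A$ is \emph{constant} on a variety if
$u^m$ is constant on it for all $m\in A\cap\Z^l$.

\begin{Lem}\label{lem:exist}
Let $F:=\Q(\lambda)$. Every subset of $\R^n$ definable in $\R^\lambda$ is a
finite union of projections to $\R^n$ of sets
\begin{equation}\label{eq:Xhat}
  \hat X=\{(x,y)\in S\cap(\R^n\times\R_{>0}^N):
  \langle\mu,\log y\rangle=0\text{ for all }\mu\in R\},
\end{equation}
where $S\subseteq\CC^n\times\Gm^N$ is a variety defined over $\R$ and
$R\subseteq\R^N$ is a subspace spanned by vectors in $F^N$.
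\end{Lem}

\begin{proof}
By model completeness \cite{Wilkie,Miller}, the set is defined by an
existential formula with parameters, involving powers with exponents in $F$.
After adding variables, this formula is a disjunction of systems of polynomial
equations and equations $u=v^\nu$ with $u,v>0$ and $\nu\in F$. Write each
remaining quantified variable as a difference of two positive ones.
\end{proof}

\begin{ThmCor}[Khovanskii \cite{Khovanskii}]\label{thm:khov}
For fixed $n,N$, a subset of $\R^n_x\times\R^N_w$ defined by real polynomial
equations of degree at most $\Delta$ in $x,w,e^{w_1},\dots,e^{w_N}$ has at most
$\poly(\Delta)$ connected components, uniformly in the coefficients.
\end{ThmCor}

\subsection{Notions from elimination theory}\label{sec:elim}

Let $K=\Q(\theta)\subseteq\R$, where $\theta$ is a finite tuple. A polynomial
over $K$ has \emph{size} at most $T$ if it equals $P(\theta,\cdot)$ for an
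integer polynomial $P$ of degree at most $T$ whose coefficients are bounded by
$e^T$. A variety has size at most $T$ if it is the zero locus of such
polynomials. Changing $\theta$ or enlarging $K$ increases sizes at most
polynomially. A variety $V$ over $\Q$ has size $\poly(\operatorname t(V))$.

The next lemma collects standard consequences of the arithmetic B\'ezout
theorem and of the equations derived from Chow forms; see
\cite[Chapters 3, 5--7]{NP} and \cite{KPS}. For (1)--(3) one applies these over
$\Q$, regarding $\theta$ as a variable point of its locus. For
$z\in\Gm^l(\Qb)$ we write $|z|:=\sum_i\operatorname h(z_i)$, with
$\operatorname h$ the absolute logarithmic Weil height.

\begin{Lem}\label{lem:elim}
Fix $K$ and the ambient dimensions, and let $V$ have size at most $T$.
\begin{enumerate}
\item $V$ has $\poly(T)$ irreducible components over $K$, each of degree and
size $\poly(T)$.
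\item The closure of the image of $V$ under a monomial map with exponents
bounded by $T$ has size $\poly(T)$.
\item If $V$ is irreducible over $K$ of codimension $r$, there are polynomials
$Q_1,\dots,Q_r$ of size $\poly(T)$ vanishing on $V$ whose differentials are
generically independent on $V$. For an irreducible complex variety of degree
$\Delta$, the same holds with complex polynomials of degree at most $\Delta$.
\item An isolated solution $z\in\Gm^l$ of a system of equations over $\Qb$ of
degree at most $\Delta\ge2$ and height at most $\eta\ge1$ satisfies
$|z|\le\Delta^{c}\eta$, where $c$ depends only on $l$.
\end{enumerate}
\end{Lem}

In the situation of (3), let $\Omega$ be a finite set of $1$-forms, defined
over the same field as $V$, whose restriction to $V$ has generic rank $j$.
Consider the matrix with rows $dQ_1,\dots,dQ_r$ and $\Omega$. A \emph{test
minor} is a minor of order $r+j$ that involves the first $r$ rows and does not
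vanish identically on $V$. Wherever it is nonzero, $V$ is smooth, its tangent
space is cut out by the $dQ_i$, and $\Omega$ has rank $j$ on that space.

\subsection{Our setting}\label{sec:setting}

We shall twice have to prove that $\#\Sigma_T\le\poly(T)$ for a sequence of
sets $\Sigma_T$, $T\ge2$. The following device spares us from tracking
exponents.

Put $I:=\{(T,x):x\in\Sigma_T\}$. Call a subset of $I$ \emph{sparse} if, for
some $C$ and every $T$, it has at most $T^C$ elements with first coordinate
$T$. The sparse sets form an ideal. If the desired bound fails, then $I$ is not
sparse, and we fix an ultrafilter on $I$ that contains no sparse set. All
objects may then depend on $(T,x)\in I$, and all assertions about them are
meant to hold on a set in the ultrafilter. Objects that do not depend on
$(T,x)$ are called \emph{fixed}. Bounded integers, such as dimensions, may be
regarded as fixed.

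\begin{Def}
A number is \emph{small} if its absolute value is at most $T^C$ for a fixed
$C$. A polynomial or variety over $K$ is small if its size is small. A subspace
of $\Q^l$ is small if it is spanned by integer vectors with small entries.

An object is \emph{listed} if it belongs to a set $\mathcal L_T$ that depends
only on $T$ and has at most $T^C$ elements, for a fixed $C$.
\end{Def}

By construction, \emph{$x$ is not listed}. Tuples of listed objects are listed,
and so is any member of a set of small cardinality determined by listed
objects. Small integers and small subspaces are listed. Small varieties need
not be.

Let $p\in\CC^n\times\Gm^N$, with torus coordinates $y$. Call a $1$-form
\emph{admissible} if it is a fixed regular form over $K$, or is $\omega_m$ for
an integer vector $m$ with small entries.

\begin{Lem}\label{lem:loc}
There is a least small variety $\Loc(p)$ containing $p$, and a least small
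listed variety $\Loc^*(p)$ containing $p$. Write $\sdim p:=\dim\Loc(p)$.
\begin{enumerate}
\item Both varieties are smooth at $p$. On either of them, a bounded collection
of admissible forms has its generic rank at all points near $p$.
\item If $M$ is an integer matrix with small entries, the fibre through $p$ of
the map $y^M$ on $\Loc(p)$ is smooth at $p$, of dimension
$\sdim p-\sdim y^M$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take a small $K$-irreducible variety through $p$ of least dimension. By
Lemma~\ref{lem:elim}(1), applied to intersections, it lies in every small
variety through $p$. In particular the test minors, which are small, do not
vanish at $p$. The same argument works among small listed varieties, because
their components are listed and their test minors can be chosen as functions of
listed data. This proves existence and (1).

The closure of the image of $\Loc(p)$ is small and contains $y^M$. The preimage
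of $\Loc(y^M)$ is small and contains $p$. Hence the image is dense in
$\Loc(y^M)$, and (2) follows from (1).
\end{proof}

\section{Sketch of proof of the main theorem}

Suppose that the bound fails. We obtain a point $x\in X^{\trans(k)}$ that lies
on a small variety $V$ of dimension at most $k$ and is not listed. We lift it
to $p=(x,y)\in\hat X$ and proceed as follows.
\begin{enumerate}
\item For each small space of monomials in $y$, we compare the dimension of the
least small variety through their values with the number of power relations
among them. We choose the space $A$ where the difference is least, and write
$z$ for the values of its monomials.
\item A Schanuel inequality and Lemma~\ref{lem:CIT} force $z$ into a fixed
group of finite rank. The choice of $A$ also gives $z\in\Loc(z)^\circ$.
\item By Theorem~\ref{thm:ML}, $z$ is listed, although we have no bound on its
height.
\item We intersect $\hat X$ with $\Loc^*(p)$ and with the coset determined by
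$z$. If $p$ is isolated in the intersection, then $x$ is listed by Khovanskii's
theorem. If it is not isolated, the choice of $A$ gives a dimension inequality
that puts $x$ in $X^{\alg(k)}$. Both cases are contradictory.
\end{enumerate}

\section{Finding small subtori}

\begin{Lem}\label{lem:group}
Let $U\subseteq\Gm^l$ be defined by polynomials of degree at most $\Delta$, let
$z\in U$, and let $\Lambda\subseteq\Z^l$ be a subgroup. Split each of these
polynomials into parts according to the classes of the exponents modulo
$\Lambda$, and suppose that every part vanishes at $z$. Let $A$ be the span of
$\Lambda\cap[-\Delta,\Delta]^l$. Then $zH_A\subseteq U$.
\end{Lem}

\begin{proof}
The exponents within one part differ by elements of $A$. So the restriction of
that part to $zH_A$ is a character times its value at $z$.
\end{proof}

In the next lemma we work in the setting of \S\ref{sec:setting}. No bound is
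assumed on $Z$ or on $\Lambda$.

\begin{Lem}\label{lem:CIT}
Let $Z\subseteq\Gm^l$ be an irreducible complex variety, and let
$\Lambda\subseteq\Q^l$ be a subspace that is constant on $Z$. There is an
irreducible variety $Z_1\supseteq Z$ with the following properties.
\begin{enumerate}
\item Every complex polynomial of small degree vanishing on $Z$ vanishes on
$Z_1$.
\item The largest subspace $A_1\subseteq\Q^l$ that is constant on $Z_1$ is
small.
\item $\dim\Lambda-\dim(\Lambda\cap A_1)\le\dim Z_1-\dim Z$.
\end{enumerate}
\end{Lem}

\begin{proof}
Among the irreducible complex varieties of small degree containing $Z$, take
$Z_1$ of least dimension. Then (1) follows from B\'ezout's theorem.

Consider the normalization of the closure of $Z_1$ in $\mathbb P^l$. Each prime
divisor $D$ on it gives a vector $v_D:=(\operatorname{ord}_Du_i)_i$, whose
entries are bounded by $\deg Z_1$. A monomial is constant on $Z_1$ exactly when
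its divisor is zero. So $A_1$ is the orthogonal complement of the $v_D$, and
Cramer's rule gives (2). The residue of $\omega_\mu$ along $D$ is
$\langle\mu,v_D\rangle$, so we also have
\begin{equation}\label{eq:res}
  \omega_\mu|_{Z_1}=0\quad\Longrightarrow\quad\mu\in(A_1)_\CC .
\end{equation}

Let $\phi$ be the monomial map given by an integer basis of $\Lambda$, and let
$j$ be its generic rank on $Z_1$. A test minor for the corresponding forms
$\omega_m$ has small degree, since $\Lambda$ affects only its coefficients. By
(1) it is nonzero at some $u_0\in Z$. Thus $\phi$ maps a neighbourhood of $u_0$
in $Z_1$ submersively onto a $j$-dimensional manifold $\mathcal N$. As $\phi$
is constant on $Z$,
\[
  j\le\dim Z_1-\dim Z.
\]

Let $E$ be the space of $\mu\in\Lambda_\CC$ for which $\omega_\mu$ vanishes on
$T_{u_0}Z_1$, so that $\dim E=\dim\Lambda-j$. For $\mu\in E$, the form
$\omega_\mu$ is the pullback under $\phi$ of a form vanishing on
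$T_{\phi(u_0)}\mathcal N$. It therefore vanishes on $T_uZ_1$ for all $u\in Z$
near $u_0$. Hence the coefficients of
$\omega_\mu\wedge dQ_1\wedge\dots\wedge dQ_r$ vanish on $Z$, where the $Q_i$
are given by Lemma~\ref{lem:elim}(3) for $Z_1$. These coefficients have small
degree, so by (1) they vanish on $Z_1$. Now \eqref{eq:res} gives
$E\subseteq(\Lambda\cap A_1)_\CC$, and (3) follows.
\end{proof}

\section{Points of a finite rank group on varying varieties}

In \S\ref{sec:vojta} and \S\ref{sec:descent} we do not use the ultrafilter, and
all varieties are defined over $\Qb$. Fix a subgroup
$G\subseteq(\Qb\cap\R_{>0})^l$ of finite rank. The height $|\cdot|$ extends to
a norm on $\Gm^l(\Qb)\otimes\R$, and balls and diameters in $G\otimes\R$ refer
to this norm. The constants $c_i$ depend only on $l$ and the rank of $G$.

Let $\Delta\ge2$. A variety in $\Gm^l$ has \emph{type} $\eta\ge1$ if it is
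defined by polynomials of degree at most $\Delta$ and projective height at most
$\eta$. Any intersection of varieties of type $\eta$ has type $\eta$. If $U$
has type $\eta$, then $zU$ has type $\eta+\Delta|z|$. Put
\[
  G(\eta):=\bigcup_{U\text{ of type }\eta}U^\circ\cap G .
\]

\subsection{Vojta's inequality}\label{sec:vojta}

We use R\'emond's inequality for hypersurfaces, keeping only the polynomial
dependence of his explicit constants on the degree.

\begin{ThmCor}[{\cite[Th\'eor\`eme 3.1]{Remond}}]\label{thm:remond}
For each $e$ there is a constant $c$ with the following property. Let
$W\subseteq\Gm^e$ be an irreducible hypersurface over $\Qb$ with an equation of
degree at most $d\ge2$ and height at most $h\ge1$. Then there are no points
$x_1,\dots,x_e\in W^\circ(\Qb)$ such that $|x_1|\ge d^ch$ and, for all $i<e$,
\[
  |x_{i+1}|\ge d^c|x_i|,\qquad
  \left|\frac{x_i}{|x_i|}-\frac{x_{i+1}}{|x_{i+1}|}\right|\le d^{-c}.
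\]
The last expression is computed in the normed space $\Gm^e(\Qb)\otimes\R$.
\end{ThmCor}

\begin{Lem}\label{lem:vojta}
The norms of elements of $G(\eta)$ that exceed $\Delta^{c_1}\eta$ lie in a
union of at most $\Delta^{c_1}$ intervals of the form
$[\varrho,\Delta^{c_1}\varrho]$.
\end{Lem}

\begin{proof}
Put $e:=l+2$. Take $z_i\in U_i^\circ\cap G$ for $i=1,\dots,e$, with each $U_i$
of type $\eta$. We place these points on a single hypersurface.

Choose linearly independent defining polynomials $P_{ij}$ for $U_i$, each
scaled to have a coefficient equal to $1$, and put
$F_i:=\sum_jP_{ij}\overline{P_{ij}}$. On real points, $F_i$ is nonnegative and
vanishes exactly on $U_i$. Let
\[
  W:=\Big\{(u,t,v)\in\Gm^{l+2}:
  v=1+\prod_{i=1}^e\big(F_i(u)+(t-i)^2\big)\Big\}.
\]
This is an irreducible hypersurface of degree $O(\Delta)$ and height
$\Delta^{O(1)}\eta$. It contains the points $x_i:=(z_i,i,1)$.

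We claim that $x_i\in W^\circ$. Suppose that
$(z_i\tau^a,i\tau^b,\tau^{b'})\in W$ for all $\tau$, where
$(a,b,b')\in\Z^{l+2}$. For real $\tau>0$ we get $\tau^{b'}\ge1$, so $b'=0$ and
the product vanishes. For $\tau$ near $1$ only its $i$-th factor can vanish.
Thus $b=0$ and $z_i\tau^a\in U_i$ for such $\tau$, hence for all $\tau$. Since
$z_i\in U_i^\circ$, we have $a=0$, which proves the claim.

Passing from $z_i$ to $x_i$ changes the norm by $O(1)$ and the direction by
$O(1/|z_i|)$. So Theorem~\ref{thm:remond} gives a constant $c_0$ such that
$G(\eta)$ contains no sequence $z_1,\dots,z_e$ whose directions are within
$\Delta^{-c_0}$ of each other and which satisfies $|z_1|\ge\Delta^{c_0}\eta$
and $|z_{i+1}|\ge\Delta^{c_0}|z_i|$.

Cover the unit sphere of $G\otimes\R$ by $\Delta^{O(1)}$ sets of diameter
$\Delta^{-c_0}$. In the cone over each set, choose intervals
$[\varrho,2\Delta^{c_0}\varrho]$ greedily from below, so as to cover the norms
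that are at least $\Delta^{c_0}\eta$. Fewer than $e$ intervals are needed.
\end{proof}

\subsection{The descent}\label{sec:descent}

For an irreducible $C\subseteq\Gm^l$, let $\kappa(C)\in[1,\infty]$ be the
infimum of those $\eta$ for which $C$ is a component of a variety of type
$\eta$. Finiteness of $\kappa(C)$ is preserved under translation by algebraic
points. Write
\[
  (U:C):=\{z\in\Gm^l:zC\subseteq U\}.
\]

\begin{Lem}\label{lem:kappa}
Suppose that $\kappa(C)<\infty$.
\begin{enumerate}
\item If $U$ has type $\eta$, then $(U:C)$ has type
$\eta+\Delta^{c_2}\kappa(C)$.
\item If the stabilizer of $C$ is finite, then
$|z|\le\Delta^{c_2}(\kappa(C)+\kappa(zC))$ for all $z\in\Gm^l(\Qb)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $C$ be a component of a variety of type $2\kappa(C)$, and choose $\dim C$
coordinates that are algebraically independent on $C$. Consider the points
$u\in C$ that lie on no other component, at which these coordinates are roots
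of unity, and which are isolated in their fibre over these coordinates. Such
points are Zariski dense in $C$, and by Lemma~\ref{lem:elim}(4) they satisfy
$|u|\le\Delta^{O(1)}\kappa(C)$. Since $(U:C)$ is the intersection of the
corresponding varieties $u^{-1}U$, we obtain (1).

For (2), let $zC$ be a component of a variety $W$ of type $2\kappa(zC)$. Choose
$u\in C$ such that $zu$ lies on no other component of $W$. If $z'\in(W:C)$ is
close to $z$, then $z'u$ lies on no other component either, so $z'C=zC$. As the
stabilizer is finite, $z$ is an isolated point of $(W:C)$. Apply (1) and
Lemma~\ref{lem:elim}(4).
\end{proof}

\begin{Prop}\label{prop:balls}
The set $G(\eta)$ is covered by $\Delta^{c_3}$ balls of radius
$\Delta^{c_3}\eta$.
\end{Prop}

\begin{proof}
Let $C\ni1$ be irreducible with $\kappa(C)<\infty$. Let $\Sigma(C)$ be the set
of $z\in G$ for which there is a variety $U_z$ of type $\eta$ with
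\[
  z\in U_z^\circ\quad\text{and}\quad zC\subseteq U_z .
\]
We show, by descending induction on $\dim C$, that $\Sigma(C)$ is covered by
$\Delta^{O(1)}$ balls of radius $\Delta^{O(1)}\eta$. The proposition is the
case $C=\{1\}$. We may assume that $\Sigma(C)$ is nonempty. Then the stabilizer
of $C$ is finite, since its translate by any $z\in\Sigma(C)$ lies in $U_z$. In
particular, there is nothing to prove when $\dim C=l$.

\smallskip\noindent\emph{Step 1: there are few scales.}
Let $\kappa_0:=\inf_{z\in\Sigma(C)}\kappa(zC)$ and choose $g\in\Sigma(C)$ with
$\kappa(gC)\le2\kappa_0$. By Lemma~\ref{lem:kappa}(2), every $z\in\Sigma(C)$
satisfies
\begin{equation}\label{eq:zg}
  |z/g|\le3\Delta^{c_2}\kappa(zC).
\end{equation}
So the points with $\kappa(zC)\le4\Delta\eta$ lie in one ball of the required
radius, and we discard them.

We have $z/g\in(U_z:gC)$. If a coset $(z/g)H$ lies in this variety, then
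$zH\subseteq U_z$, so $H$ is trivial. By Lemma~\ref{lem:kappa}(1),
\[
  z/g\in G(\eta_1),\qquad\eta_1:=\eta+2\Delta^{c_2}\kappa_0 .
\]
By Lemma~\ref{lem:vojta}, either $|z/g|\le\Delta^{c_1}\eta_1$, or $|z/g|$ lies
in one of at most $\Delta^{c_1}$ intervals $[\varrho_0,\Delta^{c_1}\varrho_0]$.
Set $\varrho:=\max(\kappa_0,4\Delta\eta)$ in the first case and
$\varrho:=\max(\varrho_0/(3\Delta^{c_2}),4\Delta\eta)$ in the second. Using
\eqref{eq:zg}, we see that the remaining points fall into $\Delta^{O(1)}$
classes, each with a number $\varrho\ge4\Delta\eta$ such that
\[
  |z/g|\le\Delta^{O(1)}\varrho\quad\text{and}\quad\kappa(zC)\ge\varrho
\]
for all $z$ in the class.

\smallskip\noindent\emph{Step 2: enlarging $C$.}
Divide each class into $\Delta^{O(1)}$ pieces of diameter at most
$\varrho/(4\Delta)$. Fix a piece $\Pi$ and a point $z_0\in\Pi$. The variety
\[
  W:=\bigcap_{z\in\Pi}(z_0/z)\,U_z
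\]
contains $z_0C$ and has type $\eta+\varrho/4<\varrho\le\kappa(z_0C)$. Hence
$z_0C$ is not a component of $W$. Let $z_0C'$ be a component of $W$ containing
it. Then $1\in C'$, $\kappa(C')<\infty$ and $\dim C'>\dim C$. Moreover
$zC'\subseteq U_z$ for all $z\in\Pi$, so $\Pi\subseteq\Sigma(C')$. The
induction hypothesis now applies to $\Pi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ML}}\label{sec:MLproof}

Enlarge $\Gamma$ so that it is divisible and contains a set of generators of
$K$. A subgroup of finite rank in the multiplicative group of a finitely
generated field is finitely generated. So $\Gamma\cap K$ has a finite basis
$\theta=(\theta',\theta'')$, which we choose so that $\theta'$ is a basis of
its subgroup of algebraic elements. Then $K=\Q(\theta)$, and we measure sizes
with respect to $\theta$.

Suppose that the theorem fails. In the setting of \S\ref{sec:setting} we obtain
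a small variety $U$, defined by polynomials $P_i(\theta,\cdot)$, and a point
\[
  z=\theta^\beta=\theta'^{\,\beta'}\theta''^{\,\beta''}\in U^\circ
\]
that is not listed. Here $\beta=(\beta',\beta'')$ is a rational matrix. We show
that $\beta$ is listed.

\smallskip\noindent\emph{Step 1: the denominator.}
Elements of $\Gamma$ that are distinct modulo $K^\times$ are linearly
independent over $K$. This is classical: since $K$ is real, an element of
$\Gamma-K$ has minimal polynomial $u^d-a$ with $d\ge2$, and so has trace zero;
now divide a linear relation by one of its terms and take traces.

Thus Lemma~\ref{lem:group} applies to $\{m\in\Z^l:z^m\in K\}$. Since
$z\in U^\circ$, this group contains $l$ independent vectors with small entries.
Its index $D$ in $\Z^l$ is therefore small, and $D\beta$ is an integer matrix.

\smallskip\noindent\emph{Step 2: the transcendental part.}
Let $\Theta$ and $Z$ be the loci over $\Qb$ of $\theta''$ and $(\theta'',z)$.
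They have the same dimension. The largest subspace that is constant on $Z$ is
\[
  \Lambda:=\{(-m\beta'',m):m\in\Q^l\},
\]
where $m$ is a row vector. Apply Lemma~\ref{lem:CIT}. Then
$A_1\subseteq\Lambda$, and $\dim Z_1-\dim\Theta\ge l-\dim A_1$. By part (1) of
that lemma, $Z_1$ lies in $\Theta\times\Gm^l$ and satisfies the equations
$P_i(\theta',\cdot,\cdot)=0$.

Hence the fibre of $Z_1$ over $\theta''$ lies in $U$ and has dimension at least
$l-\dim A_1$ at $z$. Near $z$, this fibre also lies in $zH_{A_2}$, where $A_2$
is the isomorphic projection of $A_1$ to $\Q^l$. This coset has dimension
$l-\dim A_1$, so it is contained in $U$. As $z\in U^\circ$, we get
$A_1=\Lambda$. So $\Lambda$ is small, and by Cramer's rule the integer matrix
$b:=D\beta''$ has small entries.

\smallskip\noindent\emph{Step 3: the algebraic part.}
Write $z=z'\zeta^b$, where $z':=\theta'^{\,\beta'}$ is algebraic and
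$\zeta:=\theta''^{\,1/D}$. The fixed variety $\Theta$ has a Zariski dense set
of algebraic points of bounded height, as in the proof of
Lemma~\ref{lem:kappa}. Their $D$-th roots give such a set $\mathcal E$ in the
locus of $\zeta$ over $\Qb$, with the same bound. Define $U'\subseteq\Gm^l$ by
the equations
\[
  P_i(\theta',a^D,ua^b)=0\qquad(a\in\mathcal E).
\]
These have algebraic coefficients, small degree and small height. As $z'$ is
algebraic, $z'\in U'$. As $\mathcal E$ is dense, $U'\zeta^b\subseteq U$.
Therefore $z'\in U'^{\,\circ}$.

Apply Proposition~\ref{prop:balls} to $G:=(\Gamma\cap\Qb)^l$, with $\Delta$ and
$\eta$ equal to a fixed power of $T$. It shows that $\beta'$ lies in a listed
ball of small radius, for a fixed norm. Since $D$ is listed and $D\beta'$ is
integral, $\beta'$ is listed. By Step 2, so is $\beta''$. Hence $z$ is listed,
a contradiction.\qed

\section{The main theorem}

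\subsection{The Schanuel property}

Let $F\subseteq\R$ be a finitely generated field. For a finite-dimensional
$\Q$-subspace $B\subseteq\R$, put
\[
  \delta(B):=\trdeg_FF(e^B)+\dim_F(FB)-\dim_\Q B ,
\]
where $FB$ is the $F$-linear span of $B$. This is Zilber's predimension for
powers \cite{Zilber1}.

\begin{Def}
The field $F$ has the \emph{Schanuel property} if $\delta$ is bounded below.
\end{Def}

Recall that Schanuel's conjecture is the inequality
$\trdeg_\Q\Q(B,e^B)\ge\dim_\Q B$, for all finite-dimensional $\Q$-subspaces
$B\subseteq\CC$.

\begin{Prop}\label{prop:S}
\leavevmode
\begin{enumerate}
\item Schanuel's conjecture implies that every $F$ has the Schanuel property.
\item Unconditionally, $\Q(\lambda)$ has the Schanuel property for almost every
$\lambda\in\R^s$.
\end{enumerate}
\end{Prop}

\begin{proof}
We have
$\trdeg_\Q\Q(B,e^B)\le\trdeg_\Q F+\dim_F(FB)+\trdeg_FF(e^B)$, so Schanuel's
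conjecture gives $\delta\ge-\trdeg_\Q F$. For (2), Bays, Kirby and Wilkie
\cite[Theorem 1.3]{BKW} prove that $\delta\ge0$ when the tuple $\lambda$ is
exponentially algebraically independent. The other tuples form a countable
union of sets of measure zero.
\end{proof}

\subsection{Statement of the main theorem}

\begin{ThmCor}[The main theorem]\label{thm:main}
Suppose that $F=\Q(\lambda)$ has the Schanuel property. Let $X\subseteq\R^n$ be
definable with parameters in $\R^\lambda$, let $K\subseteq\R$ be a finitely
generated field, and let $0\le k<n$. Then at most $\poly(T)$ points of
$X^{\trans(k)}$ lie on the union of all varieties of dimension at most $k$ and
size at most $T$ over $K$.
\end{ThmCor}

\subsection{Corollaries}\label{sec:cor}

Theorem~\ref{thm:intro} follows from Theorem~\ref{thm:main}, with $K=\Q$, and
Proposition~\ref{prop:S}.

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
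Let $X$ be the set of points where the $P_j$ are nonzero, the $df_i$ are
independent, and the $f_i$ take the same values as on $\gamma$. This is a
definable analytic curve, and near each point of $\gamma$ it coincides with an
arc of $\gamma$. If such an arc met an algebraic hypersurface in a set of
positive dimension, then $\gamma$ would lie in that hypersurface by analytic
continuation. Hence $\gamma\subseteq X^{\trans(k)}$ for $k\le n-2$, and
Theorem~\ref{thm:intro} applies.
\end{proof}

\section{Proof of the main theorem}

\subsection{Choosing the field and the group}

The algebraic part of a union contains the algebraic parts of its members. By
Lemma~\ref{lem:exist}, we may therefore assume that $X$ is the projection of a
single set $\hat X$ as in \eqref{eq:Xhat}.

Choose finitely many positive numbers generating a field that contains $F$, $K$
and the coefficients of the equations of $S$. Among the finite-dimensional
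$\Q$-subspaces of $\R$ containing their logarithms, fix $B$ with $\delta(B)$
least. This is the only use of the Schanuel property. Put $\Gamma:=e^B$.
Replace $K$ by the field generated by the chosen numbers and the exponentials
of a basis of $B$. Then $S$ and $R$ are defined over $K$, and $\Gamma$ is
algebraic over $K$.

\begin{Lem}\label{lem:schanuel}
Let $z\in\R_{>0}^l$. Let $R'\subseteq\R^l$ be a subspace, spanned by vectors in
$F^l$, that is orthogonal to $\log z$. Put
$\Lambda:=\{m\in\Q^l:z^m\in\Gamma\}$. Then
\[
  \trdeg_KK(z)\ge\dim R'-\dim(R'\cap\Lambda_\R).
\]
\end{Lem}

\begin{proof}
Let $B'$ be spanned by $B$ and the numbers $\log z_i$. Then
\[
  \dim_\Q(B'/B)=l-\dim\Lambda,\qquad
  \dim_F(FB'/FB)\le l-\dim(R'+\Lambda_\R).
\]
So $\delta(B')\ge\delta(B)$ gives
$\trdeg_KK(z)\ge\dim(R'+\Lambda_\R)-\dim\Lambda$.
\end{proof}

Suppose that Theorem~\ref{thm:main} fails. In the setting of
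\S\ref{sec:setting}, we obtain a point $x\in X^{\trans(k)}$ that is not listed
and lies on a small variety $V$ with $\dim V\le k$.

\subsection{Choosing the lift}

Let $g_0:=\sum_i(y_i+y_i^{-1})$, and let $g_i:=y_i$ for $1\le i\le N$. The
fibre of $\hat X$ over $x$ is closed in $\R_{>0}^N$, where $g_0$ is proper. So
it contains a point $y$ at which $(g_0,\dots,g_N)$ is lexicographically least.
Put
\[
  p:=(x,y),\qquad U:=\Loc(p),\qquad Y:=\Loc^*(p).
\]
Then $U\subseteq Y\subseteq S$ and $U\subseteq V\times\Gm^N$.

We write $\pi$ for the projection to $\CC^n$, and $\omega_R$ for the forms
$\omega_\mu$ with $\mu$ in a fixed basis of $R$ over $F$. Since $Y$ is defined
over $K\subseteq\R$ and is smooth at the real point $p$, the set $Y(\R)$ is a
manifold of dimension $\dim Y$ near $p$.

\begin{Lem}\label{lem:lift}
The forms $dx_1,\dots,dx_n$ and $\omega_R$ have no nonzero common null vector
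in $T_pY$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:loc}(1), these forms have constant rank near $p$. So the
common level set of their primitives through $p$ is a germ of a submanifold
$\mathcal M_0\subseteq Y(\R)$. It lies in the fibre of $\hat X$ over $x$.

The function $g_0$ has a minimum on $\mathcal M_0$ at $p$. Adding $dg_0$ to the
forms therefore does not raise their rank at $p$. By Lemma~\ref{lem:loc}(1), it
does not raise the rank near $p$ either, so $g_0$ is constant on
$\mathcal M_0$. Then $g_1$ has a minimum on $\mathcal M_0$ at $p$, and is
constant for the same reason. Continuing in this way, we find that all the
$y_i$ are constant on $\mathcal M_0$. Thus $\mathcal M_0=\{p\}$.
\end{proof}

\subsection{Main ingredient: a listed coset}

For a small subspace $A\subseteq\Q^N$, let $y^A$ denote $y^M$, where the rows
of $M$ form an integer basis of $A$ with small entries, chosen as a function of
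$A$. By Lemma~\ref{lem:loc}, $\sdim y^A$ does not depend on this choice. Put
\[
  \varepsilon(A):=\sdim y^A-\dim(R\cap A_\R).
\]
Choose a small $A$ with $\varepsilon(A)$ least and, subject to this, with
$l:=\dim A$ least. Put $z:=y^A\in\R_{>0}^l$.

\begin{Prop}\label{prop:listed}
The point $z$ is listed.
\end{Prop}

\begin{proof}
We may assume that $l\ge1$. Identify $A$ with $\Q^l$ by means of the chosen
basis, and let $R'\subseteq\R^l$ correspond to $R\cap A_\R$. Small subspaces of
$\Q^l$ give small subspaces of $A$. So, by the choice of $A$, every small
$A'\subsetneq\Q^l$ satisfies
\begin{equation}\label{eq:min}
  \sdim z-\sdim z^{A'}<\dim R'-\dim(R'\cap A'_\R).
\end{equation}
By Lemma~\ref{lem:loc}(2), the left side is the dimension at $z$ of
$\Loc(z)\cap zH_{A'}$.

\smallskip\noindent\emph{Step 1: $z\in\Loc(z)^\circ$.}
Suppose that $zH\subseteq\Loc(z)$ for a subtorus $H$ of positive dimension.
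Distinct characters of $H$ are linearly independent, so Lemma~\ref{lem:group}
applies to the group of characters trivial on $H$. It gives a small
$A'\ne\Q^l$ with $zH_{A'}\subseteq\Loc(z)$. The left side of \eqref{eq:min} is
then $l-\dim A'$, while the right side is at most $l-\dim A'$. This is a
contradiction.

\smallskip\noindent\emph{Step 2: $z$ is algebraic over $K$.}
Let $Z$ be the locus of $z$ over $\overline K$, and let $\Lambda$ be as in
Lemma~\ref{lem:schanuel}. Then $\Lambda$ is constant on $Z$. Take $Z_1$ and
$A_1$ from Lemma~\ref{lem:CIT}. The two lemmas give
\begin{align*}
  \dim(R'\cap(A_1)_\R)
  &\ge\dim(R'\cap\Lambda_\R)-\big(\dim\Lambda-\dim(\Lambda\cap A_1)\big)\\
  &\ge(\dim R'-\dim Z)-(\dim Z_1-\dim Z)\\
  &=\dim R'-\dim Z_1 .
\end{align*}
So for $A'=A_1$, the right side of \eqref{eq:min} is at most $\dim Z_1$. The
left side is at least $\dim Z_1$, because
$z\in Z_1\subseteq\Loc(z)\cap zH_{A_1}$ by Lemma~\ref{lem:CIT}(1). Hence
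$A_1=\Q^l$, and $Z$ is a point.

\smallskip\noindent\emph{Step 3: $z\in\Gamma^l$.}
By Step 2 and Lemma~\ref{lem:schanuel}, $R'\subseteq\Lambda_\R$. So $\Lambda$
contains the least rational subspace $A'$ with $R'\subseteq A'_\R$.

We check that $A'$ is small. The space $R'$ is the preimage of the fixed space
$R$ under an integer matrix with small entries. By Cramer's rule, it is spanned
by vectors $\sum_i\nu_im_i$, where the $\nu_i$ are fixed real numbers, linearly
independent over $\Q$, and the $m_i$ are integer vectors with small entries.
The vectors $m_i$ that occur span $A'$.

For this $A'$ the right side of \eqref{eq:min} is zero, and the left side is
nonnegative. Hence $A'=\Q^l$, so $\Lambda=\Q^l$ and $z\in\Gamma^l$.

\smallskip
By Steps 1 and 3, $z\in\Loc(z)^\circ\cap\Gamma^l$. Since $\Loc(z)$ is small,
Theorem~\ref{thm:ML} shows that $z$ is listed.
\end{proof}

\subsection{Establishing the theorem}

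Let $U_z\subseteq Y_z$ be the germs at $p$ of the fibres of the map $y^A$ in
$U$ and in $Y$. Both are smooth by Lemma~\ref{lem:loc}. Put
\[
  \rho:=\dim R-\dim(R\cap A_\R).
\]
The inequality $\varepsilon(\Q^N)\ge\varepsilon(A)$ gives
\[
  \dim U_z=\sdim p-\sdim z\ge\sdim y-\sdim z\ge\rho .
\]

By Lemma~\ref{lem:loc}(1), the forms $\omega_R$ have constant rank on $Y_z$.
This rank is at most $\rho$, because $\omega_\mu$ vanishes on $Y_z$ for
$\mu\in A_\R$. Since $Y\subseteq S$, the germ $\mathcal M:=\hat X\cap Y_z$ is
the real level set of their primitives. It is therefore a real analytic
manifold, and its dimension $m$ satisfies
\begin{equation}\label{eq:m}
  m\ge\dim Y_z-\rho\ge\dim Y_z-\dim U_z .
\end{equation}

\smallskip\noindent\emph{Case 1: $m=0$.}
Then $p$ is an isolated point of the set of $(x',y')\in\hat X\cap Y$ with
$y'^{\,A}=z$. This set is determined by $Y$, $A$ and $z$. The first two are
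listed by construction, and $z$ is listed by Proposition~\ref{prop:listed}. In
the coordinates $(x',\log y')$, the set is defined by equations of small degree
as in Theorem~\ref{thm:khov}. So it has a small number of isolated points.
Hence $x$ is listed, a contradiction.

\smallskip\noindent\emph{Case 2: $m\ge1$.}
Since $\pi(U_z)\subseteq V$, the rank of $\pi$ on $T_pU_z$ is at most $k$. By
\eqref{eq:m}, its rank on $T_pY_z$ is at most $k+m$. By
Lemma~\ref{lem:loc}(1), this is its generic rank on the irreducible component
of the fibre through $p$. So $\pi(Y_z)$ lies in a complex variety $W_0$ with
$\dim W_0\le k+m$.

By Lemma~\ref{lem:lift}, $\pi$ is an immersion on $\mathcal M$. Thus
$X\cap W_0$ contains a germ at $x$ of a real manifold of dimension $m$.
Intersect with $m-1$ general real hyperplanes through $x$. We obtain a variety
of dimension at most $k+1$ that contains an arc of $X$ through $x$, and we may
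enlarge it to have dimension exactly $k+1$. Hence $x\in X^{\alg(k)}$, again a
contradiction.

\smallskip
This proves Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{BKW}
M.~Bays, J.~Kirby and A.~J. Wilkie,
\emph{A Schanuel property for exponentially transcendental powers},
Bull. Lond. Math. Soc. \textbf{42} (2010), 917--922.

\bibitem{BCN}
G.~Binyamini, O.~Carmon and D.~Novikov,
\emph{Logarithmic--exponential preparation in sharply o-minimal structures},
arXiv:2609.20668.

\bibitem{BHKS}
G.~Binyamini, N.~Hirata-Kohno, M.~Kawashima and Y.~Salant,
\emph{Counting theorems for algebraic relations}, arXiv:2604.15189.

\bibitem{BNZ}
G.~Binyamini, D.~Novikov and B.~Zak,
\emph{Wilkie's conjecture for Pfaffian structures},
Ann. of Math. (2) \textbf{199} (2024), 795--821.

\bibitem{BS}
G.~Binyamini and Y.~Salant,
\emph{Sharp zero estimates for trajectories of polynomial vector fields},
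arXiv:2609.24148.

\bibitem{BMZ}
E.~Bombieri, D.~Masser and U.~Zannier,
\emph{Anomalous subvarieties---structure theorems and applications},
Int. Math. Res. Not. (2007), Art. ID rnm057.

\bibitem{Dill}
G.~A. Dill, \emph{Generalized Vojta--R\'emond inequality},
Int. J. Number Theory \textbf{16} (2020), 107--120.

\bibitem{Khovanskii}
A.~G. Khovanskii, \emph{Fewnomials},
Transl. Math. Monogr. \textbf{88}, Amer. Math. Soc., 1991.

\bibitem{KPS}
T.~Krick, L.~M. Pardo and M.~Sombra,
\emph{Sharp estimates for the arithmetic Nullstellensatz},
Duke Math. J. \textbf{109} (2001), 521--598.

\bibitem{Laurent}
M.~Laurent, \emph{\'Equations diophantiennes exponentielles},
Invent. Math. \textbf{78} (1984), 299--327.

\bibitem{Miller}
C.~Miller, \emph{Expansions of the real field with power functions},
Ann. Pure Appl. Logic \textbf{68} (1994), 79--94.

\bibitem{NP}
Yu.~V. Nesterenko and P.~Philippon (eds.),
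\emph{Introduction to algebraic independence theory},
Lecture Notes in Math. \textbf{1752}, Springer, 2001.

\bibitem{OAI}
OpenAI, proof of Schanuel's conjecture with a Lean formalization, announced
December 12, 2026. See also OpenAI, \emph{Monodromy and algebraic relations
among periods}, preprint, December 2026, and the account in W.~M. Lawton,
arXiv:2603.03110, Remark 1.

\bibitem{Remond}
G.~R\'emond, \emph{Sur les sous-vari\'et\'es des tores},
Compositio Math. \textbf{134} (2002), 337--366.

\bibitem{Wilkie}
A.~J. Wilkie,
\emph{Model completeness results for expansions of the ordered field of real
numbers by restricted Pfaffian functions and the exponential function},
J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\bibitem{Zilber1}
B.~Zilber, \emph{Raising to powers in algebraically closed fields},
J. Math. Log. \textbf{3} (2003), 217--238.

\bibitem{Zilber2}
B.~Zilber, \emph{The theory of exponential sums}, arXiv:1501.03297.

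\end{thebibliography}
\end{document}
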